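\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\NL}{\mathrm{NL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\pure}{\mathrm{pure}}

\begin{document}

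\title[Theta series and non-tautological cycles]{Theta series and non-tautological cycles on the moduli space of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Noether--Lefschetz cycles on the moduli space $\A_g$ of principally polarized abelian varieties. To a cusp form of weight $2g$ we attach compactly supported theta series on $\A_g$ whose periods over these cycles are critical $L$-values. This proves, for all $g$, the conjecture of Garc\'ia, Greer and Iribar L\'opez that modularity accounts for all relations among the cycles $\NL_{g,d}$. It also shows that every product locus $\A_r\times\A_{g-r}$ is non-tautological when $g=6$ or $g\geq8$. Combined with Arthur's classification, it determines the even pure cohomology of $\A_g$, and proves the Hodge conjecture for $\A_g$, up to codimension $2g-6$ when $g\geq 10$.
\end{abstract}

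\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Noether--Lefschetz cycles}
Let $\A_g$ be the moduli stack of complex principally polarized abelian varieties of dimension $g$. The Chern classes $\lambda_i$ of the Hodge bundle generate the tautological ring $R^*(\A_g)$, which we regard as a subring of $H^{2*}(\A_g)$. Further algebraic classes come from orthogonal splittings
\begin{equation}\label{splitting}
V=U\oplus U^\bot
\end{equation}
of the symplectic space $V=\R^{2g}$. We consider two families of them.
\begin{enumerate}
\item Case A: the product locus $\A_r\times\A_{g-r}\to\A_g$, of codimension $r(g-r)$.
\item Case B: the cycle $\NL_{g,d}\to\A_g$ of codimension $g-1$. It parametrizes homomorphisms from an elliptic curve under which the polarization pulls back to degree $d\geq1$.
\end{enumerate}
The families overlap in $\NL_{g,1}=\A_1\times\A_{g-1}$. Put $[\NL_{g,0}]=(-1)^g\lambda_{g-1}/24$.

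Let $M_{2g}\supset S_{2g}$ be the spaces of modular forms and cusp forms of weight $2g$ for $\SL_2(\Z)$, and let $\ell=\dim S_{2g}$. Garc\'ia, Greer and Iribar L\'opez \cite[Theorem 1]{GGI} and Yao \cite[Theorem 1.1]{Yao} proved that for $g\geq2$
\begin{equation}\label{modularity}
\sum_{d\geq0}[\NL_{g,d}]\,q^d\in H^{2g-2}(\A_g)\otimes M_{2g}.
\end{equation}
Hence the classes $[\NL_{g,d}]$ span a space of dimension at most $\dim M_{2g}$. Conjecture 2 of \cite{GGI} predicts equality. Our first result proves it.

\begin{theorem}\label{thmA}
For every $g\geq2$, the classes $[\NL_{g,1}],\ldots,[\NL_{g,\ell}]$ are linearly independent in $H^{2g-2}(\A_g)/R^{g-1}(\A_g)$. The span of all the $[\NL_{g,d}]$, $d\geq0$, has dimension $\dim M_{2g}$. Thus a relation $\sum c_d[\NL_{g,d}]=0$ holds in cohomology if and only if $\sum c_d\,a_d(f)=0$ for every $f=\sum a_d(f)q^d\in M_{2g}$.
\end{theorem}

Canning, Molcho, Oprea and Pandharipande \cite[Question A]{CMOP} asked which product loci are non-tautological. In \cite[\S1.6]{COP} it is predicted that $[\A_1\times\A_{g-1}]$ is non-tautological for $g=6$ and for all $g\geq8$. We prove this for all products of two factors.

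\begin{theorem}\label{thmB}
Let $g=6$ or $g\geq8$, and let $1\leq r\leq g-1$. Then $[\A_r\times\A_{g-r}]$ is not tautological in cohomology, and therefore not in the Chow ring.
\end{theorem}

\begin{remark}
In cohomology, all algebraic classes are tautological for $g\leq5$ by \cite[Proposition 7]{COP}, and so is $[\A_1\times\A_6]$ by \eqref{modularity}. So the only products of two factors that we leave undecided in cohomology are $\A_2\times\A_5$ and $\A_3\times\A_4$. We do not prove any relation in the Chow ring.
\end{remark}

Let $H^j_\pure(\A_g)=W_jH^j(\A_g)$ be the image of the cohomology of a smooth compactification. It contains all algebraic classes. Ta\"ibi \cite[Theorem 33]{HT} showed that it is tautological for $j<2g-2$. Our last result describes it in even degrees up to about twice this bound.

\begin{theorem}\label{thmC}
Let $g\geq5$ and $2p<\min\{4g-10,\ g(g+2)/4\}$. For $g\geq10$ this means $p\leq2g-6$. Then the map
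\begin{align*}
R^p(\A_g)\oplus R^{p-g+1}(\A_g)^{\oplus\ell}&\longrightarrow H^{2p}_\pure(\A_g),\\
(\gamma_0,\gamma_1,\ldots,\gamma_\ell)&\longmapsto\gamma_0+\sum_{d=1}^\ell\gamma_d\,[\NL_{g,d}]
\end{align*}
is an isomorphism. In particular every class in $H^{2p}_\pure(\A_g)$ is algebraic, so the Hodge conjecture holds for $\A_g$ in codimension $p$.
\end{theorem}

Like Ta\"ibi's theorem, Theorem \ref{thmC} rests on Arthur's classification \cite{Arthur}. Theorems \ref{thmA} and \ref{thmB} do not use it. The modularity \eqref{modularity} enters only through the upper bound in Theorem \ref{thmA}.

\subsection{Related works}
The class $[\A_1\times\A_5]$ was shown to be non-tautological by Canning, Oprea and Pandharipande \cite{COP}. Iribar L\'opez \cite{IL} treated $[\A_1\times\A_{g-1}]$ for $g=12$ and for even $g\geq16$. Both arguments pull back to moduli spaces of curves. The modularity of the generating series was conjectured in \cite{GL,IL} and suggested by Pixton. A third proof of \eqref{modularity}, by Cheek, Tamura and Xia, is reported in \cite{GGI}.

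Theorem \ref{thmA} was proved in \cite{GGI} for $g\leq7$, for $g=12$ and for even $g$ with $16\leq g\leq6000$, using the numerical verification of Maeda's conjecture. It is observed there that Theorem \ref{thmA} and the computations of \cite{HT,CPT} imply the case $p=g-1$ of Theorem \ref{thmC}. The analogue of Theorem \ref{thmC} for orthogonal Shimura varieties is due to Bergeron, Li, Millson and Moeglin \cite{BLMM}.

Our method resembles the work of Shi \cite{Shi} on cycles attached to splittings \eqref{splitting} in compact quotients. Shi multiplies a holomorphic form of Anderson \cite{Anderson} by an anti-holomorphic one and sums the resulting cocycle over lattice vectors. After unfolding, the integrals are shown to be nonzero by dilating the vectors and estimating the majorant. Our argument has similar steps. One difference is that \cite{Shi} treats vectors with non-degenerate Gram matrix, and these give Poincar\'e duals of cycles. We sum over pairs of vectors with Gram matrix zero, and these give test forms supported near the boundary.

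Several other ingredients have precedents.
\begin{enumerate}
\item The form $\nu$ of Section \ref{cocycle} represents one of the classes in Kostant's theorem \cite{Kostant}. Coupling such a class with a cusp form is Harder's description of boundary cohomology \cite{Harder}.
\item Sums of such forms with a cut-off are the pseudo-Eisenstein forms with which Rohlfs and Speh \cite{RS} detect residual cohomology classes.
\item Periods over $\Sp\times\Sp$ of residual Eisenstein series were reduced to periods on a Levi subgroup by Ginzburg, Rallis and Soudry \cite{GRS}. The boundary behavior of Kudla--Millson classes was determined by Funke and Millson \cite{FM}.
\end{enumerate}

\subsection{Sketch of the proof of the main theorems}
Given $f\in S_{2g}$ and a closed form $\eta$ on $\A_{g-2}$, we construct a closed form $\Theta(f,\eta)$ on $\A_g$ of degree $2g+\deg\eta$. If $\eta$ has compact support, then so does $\Theta(f,\eta)$, and it pairs to zero with every tautological class. Write $\Lambda(f,k)=\int_0^\infty f(iy)y^{k-1}dy$. The key identities are
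\begin{align}
\int_{\A_r\times\A_{g-r}}\Theta(f,\eta)&=\pm\tfrac12\,\Lambda(f,2g-2r)\int_{\A_{r-1}\times\A_{g-r-1}}\eta,\label{periodA}\\
\int_{\NL_{g,d}}\Theta(f,\eta)&=\pm\tfrac12\,\Lambda(T_df,2g-2)\int_{\A_{g-2}}\eta,\label{periodB}
\end{align}
where $T_d$ is the Hecke operator. To prove them we dilate the lattice vectors, which does not change the cohomology class. After a large dilation, only isotropic planes compatible with \eqref{splitting} contribute, and for those the cocycle factors. Theorems \ref{thmA} and \ref{thmB} follow from the non-vanishing of the $L$-values.

In the range of Theorem \ref{thmC}, the non-invariant $L^2$ harmonic forms of even degree have generators in degrees $2g-2$ and $2g$. Those of degree $2g-2$ are accounted for by Theorem \ref{thmA}. The remaining ones are obtained by projecting the forms $\Theta(f,1)$, which are square integrable and exact. So they add nothing to $H^*(\A_g)$.

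\subsection{Outline of the paper}
Section \ref{cycles} describes the cycles and the tautological ring. Section \ref{cocycle} constructs the cocycle and Section \ref{theta} the theta series. Section \ref{periods} proves \eqref{periodA}, \eqref{periodB} and Theorems \ref{thmA} and \ref{thmB}, assuming an estimate for the majorant. That estimate is proved in Section \ref{estimates}, together with square integrability. Section \ref{puresection} proves Theorem \ref{thmC}.

\subsection{Notations and conventions}
Unless stated otherwise $g\geq3$, and we put $n=2g-2$. Cohomology has rational coefficients, extended to $\C$ when differential forms are used. A form on $\Gamma\backslash X$ is a $\Gamma$-invariant form on $X$. Integrals are taken in the sense of stacks: $\int_{\Gamma\backslash X}=[\Gamma:\Gamma']^{-1}\int_{\Gamma'\backslash X}$ for $\Gamma'$ torsion free of finite index. The class of a cycle is the pushforward of its fundamental class. The stack $\A_0$ is a point, and $R^j=0$ for $j<0$. The symbol $\bot$ always refers to the symplectic form.

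\part{Cycles on the moduli space of abelian varieties}

\section{Noether--Lefschetz cycles and tautological classes}\label{cycles}

\subsection{}
Let $\cL=\Z^{2g}$ have symplectic form $(\,,)$ and symplectic basis $e_1,\ldots,e_g$, $e_1',\ldots,e_g'$. Put $V=\cL\otimes\R$, $G=\Sp(V)$ and $\Gamma=\Sp(\cL)$. Let $D=D(V)$ be the set of $J\in G$ such that $J^2=-1$ and the \emph{majorant}
\[(u,v)_J=(u,Jv)\]
is positive definite. Then $\A_g=\Gamma\backslash D$, and the dual of the Hodge bundle has fiber $(V,J)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
|(u,v)|\leq\|u\|_J\|v\|_J.
\end{equation}
For a non-degenerate subspace $U$, let
\[D(U,U^\bot)=\{J\in D\mid JU=U\}=D(U)\times D(U^\bot).\]

We define a $\Gamma$-stable set $\cM$ of sublattices $M\subset\cL$ in each case.
\begin{enumerate}
\item Case A: $M$ is unimodular of rank $2r$. Here we put $d=1$.
\item Case B: $M$ has a basis $m,m'$ with $(m,m')=d$. It need not be primitive.
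\end{enumerate}
Let $Z=\coprod_{M\in\cM}D(M_\R,M_\R^\bot)$. Then $\Gamma\backslash Z$ is $\A_r\times\A_{g-r}$ in case A. It is $\NL_{g,d}$ in case B, where $M$ is the image of the first homology of the elliptic curve. In both cases the projection $p_M$ onto $M_\R$ along $M_\R^\bot$ satisfies
\begin{equation}\label{integrality}
d\cdot p_M(\cL)\subset\cL.
\end{equation}

\subsection{}
By van der Geer \cite{vdG}, the relations among the $\lambda_i$ in the Chow ring of $\A_g$ are generated by $\lambda_g=0$ and $(\sum\lambda_i)(\sum(-1)^i\lambda_i)=1$. The resulting ring is the Chow ring of the Lagrangian Grassmannian $\LG_{g-1}$. So $\lambda_i\mapsto\lambda_i$ defines a homomorphism
\begin{equation}\label{bar}
R^*(\A_g)\to R^*(\A_{g-2}),\qquad\gamma\mapsto\bar\gamma,
\end{equation}
which is bijective in degrees at most $g-3$.

By \cite[Theorem 3]{CMOP}, $\lambda_g$ vanishes on the boundary of a toroidal compactification. Therefore $\epsilon_g(\xi)=\int\tilde\xi\,\lambda_g$ is independent of the extension $\tilde\xi$ of a cycle $\xi$ on $\A_g$. The functional $\epsilon_g$ induces a perfect pairing on the tautological ring \cite[\S1.4]{CMOP}.

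\begin{lemma}\label{nonzero}
For every $g\geq1$ the tautological ring injects into $H^*(\A_g)$. For $0\leq r\leq g$, the class $[\A_r\times\A_{g-r}]$ is nonzero in $H^*(\A_g)$.
\end{lemma}
\begin{proof}
Use a smooth toroidal compactification. If $\xi$ vanishes in $H^*(\A_g)$, then the cohomology class of $\tilde\xi$ is pushed forward from a resolution of the boundary, by \cite[Corollaire 8.2.8]{Deligne}. Hence $\epsilon_g(\xi\gamma)=0$ for all tautological $\gamma$. This gives the first claim.

Put $k_1=\binom r2$ and $k_2=\binom{g-r}2$. The product map extends to suitable toroidal compactifications, and the Hodge bundle pulls back to a direct sum. So
\[\epsilon_g\big(\lambda_1^{k_1+k_2}[\A_r\times\A_{g-r}]\big)=\binom{k_1+k_2}{k_1}\epsilon_r(\lambda_1^{k_1})\,\epsilon_{g-r}(\lambda_1^{k_2}).\]
This is nonzero, since $\lambda_1$ corresponds up to sign to an ample class on the Lagrangian Grassmannian.
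\end{proof}

\part{Theta series attached to isotropic planes}

\section{The special cocycle}\label{cocycle}

\subsection{}
Let $\vol$ be the symplectic volume form of $V$, normalized so that $\cL$ has covolume one, and extend it to $V\otimes\C$. For $w\in V\otimes\C$ define
\[\varphi(w)=(J\mapsto Jw)^*\vol\in\Omega^{2g}(D).\]
This form is closed, and $w\mapsto\varphi(w)$ is $G$-equivariant.

\begin{remark}
The matrix $dJ$ interchanges the two eigenspaces of $J$, and its two blocks have Hodge types $(1,0)$ and $(0,1)$. So $\varphi=\varphi^+\wedge\varphi^-$ is a product of two determinants, of types $(g,0)$ and $(0,g)$. Up to the Gaussian factor, $\varphi^+$ is Anderson's form, and this product is the rank one construction of \cite[\S5.2]{Shi}. There $\varphi^+(w)$ is paired with its complex conjugate. Here it is paired with the conjugate of $\varphi^+(\bar w)$.
\end{remark}

\subsection{Isotropic frames}
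An \emph{isotropic frame} is a linearly independent pair $\bx=(x_1,x_2)\in V^2$ with $(x_1,x_2)=0$. Let $I$ be its span and $W=I^\bot/I$. For $J\in D$ the space $I\oplus JI$ is non-degenerate, and
\begin{equation}\label{Iperp}
I^\bot=I\oplus(I\oplus JI)^\bot
\end{equation}
is an orthogonal sum for the majorant. The second summand is $J$-stable and maps isomorphically to $W$. This defines a map $\pr_\bx:D\to D(W)$.

Let $\mathfrak H$ be the upper half plane. Define functions $a>0$ and $\tau\in\mathfrak H$ on $D$ by
\begin{equation}\label{gram}
\big((x_i,x_j)_J\big)=\frac ay\begin{pmatrix}1&\operatorname{Re}\tau\\ \operatorname{Re}\tau&|\tau|^2\end{pmatrix},\qquad y=\operatorname{Im}\tau.
\end{equation}
Let $s_1,s_2\in JI$ be determined by $(x_i,s_j)=\delta_{ij}$. For fixed real $X,Y$, the map $J\mapsto Xs_1+Ys_2$ takes values in a fixed coset of $I^\bot$. The volume form $\vol(s_1,s_2,\cdots)$ on $I^\bot$ does not depend on $J$. Let
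\[\nu_\bx(X,Y)=\sum_{j=0}^nX^{n-j}Y^j\nu_{\bx,j}\in\Omega^n(D)\]
be its pullback under this map. Each $\nu_{\bx,j}$ is closed. All these constructions are $G$-equivariant in $(J,\bx)$.

\begin{lemma}\label{factor}
At a point $J\in D$, put $w=x_2-\tau x_1$. Then at this point
\[\varphi(w)=2(-1)^ga^{2g-1}\,da\wedge d\tau\wedge\nu_\bx(1,\tau).\]
\end{lemma}
\begin{proof}
Fix $\tau_0$ and $w=x_2-\tau_0x_1$. We have $Jw=l_1s_1+l_2s_2$ with $l_j=(x_j,w)_J$. Since $ds_j$ takes values in $I^\bot$, we get $\varphi(w)=dl_1\wedge dl_2\wedge\nu_\bx(l_1,l_2)$. At a point where $\tau=\tau_0$, equation \eqref{gram} gives $(l_1,l_2)=-ia(1,\tau)$ and
\[dl_1=-i\,da+\frac ay\,d\tau,\qquad dl_2=-i\tau\,da+\frac{a\bar\tau}y\,d\tau.\]
Hence $dl_1\wedge dl_2=-2a\,da\wedge d\tau$, and the formula follows.
\end{proof}

For $\sigma=(\sigma_{ij})\in\SL_2(\R)$ and a homogeneous polynomial $F$ of degree $n$, put
\begin{align*}
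\sigma\cdot\bx&=(\sigma_{22}x_1+\sigma_{21}x_2,\ \sigma_{12}x_1+\sigma_{11}x_2),\\
(F|\sigma)(X,Y)&=F(\sigma_{22}X+\sigma_{21}Y,\ \sigma_{12}X+\sigma_{11}Y).
\end{align*}
Replacing $\bx$ by $\sigma\cdot\bx$ does not change $a$, $\pr_\bx$ or the volume form on $I^\bot$. It follows from the definitions that
\begin{equation}\label{change}
\tau_{\sigma\cdot\bx}=\sigma(\tau_\bx),\qquad\nu_{\sigma\cdot\bx}|\sigma=\nu_\bx.
\end{equation}

\subsection{Restriction to a splitting}
\begin{lemma}\label{restriction}
Let $V=U_1\oplus U_2$ be an orthogonal splitting with $\dim U_i=2r_i>0$.
\begin{enumerate}
\item If $I\subset U_1$ or $I\subset U_2$, then $\nu_\bx$ restricts to zero on $D(U_1,U_2)$.
\item Suppose $x_i\in U_i$ for $i=1,2$. Put $B_i=\{s\in U_i\mid(x_i,s)=1\}$ and $W_i=(x_i^\bot\cap U_i)/\R x_i$. Then $(a,y,s_1,s_2,\pr_\bx)$ is a diffeomorphism
\[D(U_1,U_2)\to\R_{>0}^2\times B_1\times B_2\times D(W_1,W_2).\]
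On $D(U_1,U_2)$ we have $\tau=iy$ and
\[\nu_\bx(X,Y)=X^{2r_1-1}Y^{2r_2-1}\mu_1\wedge\mu_2.\]
Here $\mu_i$ is a translation invariant volume form on $B_i$ such that $(x_i,\cdot)\wedge\mu_i$ is, up to sign, the symplectic volume form of $U_i$.
\item In the situation of (2), orient $D(U_1,U_2)$ by $da\wedge dy\wedge\mu_1\wedge\mu_2$ and the complex orientation of $D(W_1,W_2)$. This differs from the complex orientation by a sign depending only on $r_1$ and $r_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $I\subset U_i$, then $s_1,s_2\in U_i$. So $ds_1$ and $ds_2$ take values in $I^\bot\cap U_i$, which has dimension $2r_i-2<n$. This proves (1).

In (2) the matrix \eqref{gram} is diagonal, with entries $q_1=a/y$ and $q_2=ay$, and $s_i=Jx_i/q_i$. On the plane spanned by $x_i$ and $s_i$, the map $J$ is determined by $q_i$. On the complement of this plane in $U_i$ it is determined by a point of $D(W_i)$. All these data can be prescribed freely, which gives the diffeomorphism. Next, $I^\bot$ is the sum of the spaces $x_i^\bot\cap U_i$, of dimension $2r_i-1$. The differential of $Xs_1+Ys_2$ scales them by $X$ and $Y$ respectively, which gives the formula for $\nu_\bx$.

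Finally, $G$ acts holomorphically on $D$ and transitively on the configurations $(U_1,U_2,x_1,x_2)$. This proves (3).
\end{proof}

\section{The theta series}\label{theta}

\subsection{}
Consider differential forms $\alpha(F)$ on $\mathfrak H$ depending linearly on a homogeneous polynomial $F$ of degree $n$. We call $\alpha$ \emph{equivariant} if $\sigma^*\alpha(F)=\alpha(F|\sigma)$ for all $\sigma\in\SL_2(\Z)$. In that case
\[\alpha(\nu_\bx):=\sum_j\tau_\bx^*\alpha(X^{n-j}Y^j)\wedge\nu_{\bx,j}\]
depends only on the $\SL_2(\Z)$-orbit of $\bx$, by \eqref{change}.

For $f\in S_{2g}$, the Eichler--Shimura form $\alpha_f^0(F)=f(\tau)F(1,\tau)\,d\tau$ is closed and equivariant. By Lemma \ref{factor},
\begin{equation}\label{link}
f(\tau)\,\varphi(x_2-\tau x_1)=2(-1)^ga^{2g-1}\,da\wedge\alpha_f^0(\nu_\bx).
\end{equation}
This form remains closed when it is multiplied by any function of $a$. Note that $2ay=\|x_2-\tau x_1\|_J^2$, so such a function plays the role of the Gaussian. To get compact support, we take a compactly supported function of $a$, and we also modify $\alpha^0_f$ near the cusps.

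\begin{lemma}\label{truncation}
There is a closed equivariant $1$-form $\alpha_f$, linear in $f$, which vanishes for $y\geq3$ and satisfies
\[\int_b^{i\infty}\alpha_f(F)=\int_b^{i\infty}f(\tau)F(1,\tau)\,d\tau\]
along the vertical line through any rational number $b$.
\end{lemma}
\begin{proof}
Let $\rho(y)$ be smooth, equal to $0$ for $y\leq2$ and to $1$ for $y\geq3$. The function $\rho(y)\int_{i\infty}^\tau\alpha_f^0(F)$ is equivariant under the stabilizer of $i\infty$. Distinct $\SL_2(\Z)$-translates of $\{y>1\}$ are disjoint. So it extends from $\{y>1\}$ to a smooth equivariant function $\beta(F)$ supported on these translates. Put $\alpha_f=\alpha_f^0-d\beta$. Since $f$ is cuspidal, $\beta(F)$ tends to zero at both ends of the vertical line.
\end{proof}

\subsection{}
Let $\mathcal X$ be the set of isotropic frames $\bx$ that are bases of $I\cap\cL$. It is the $\Gamma$-orbit of $\bx_0=(e_1,e_2)$. For $\bx\in\mathcal X$, the image of $I^\bot\cap\cL$ in $W$ is a unimodular lattice. So a form $\eta$ on $\A_{g-2}$ defines a form on $D(W)$.

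Fix a smooth function $\chi$ on $\R_{>0}$ equal to $-1$ on $(0,\frac12]$ and to $0$ on $[1,\infty)$.

\begin{definition}
For $f\in S_{2g}$, a closed form $\eta$ on $\A_{g-2}$ and $t\geq1$, put
\begin{align*}
\Phi_t(f,\eta,\bx)&=d\big(\chi(ta)\big)\wedge\alpha_f(\nu_\bx)\wedge\pr_\bx^*\eta,\\
\Theta_t(f,\eta)&=\sum_{\bx\in\SL_2(\Z)\backslash\mathcal X}\Phi_t(f,\eta,\bx).
\end{align*}
We write $\Theta=\Theta_1$.
\end{definition}

The parameter $t$ records the dilation $\bx\mapsto\sqrt t\,\bx$, which multiplies $a$ by $t$. Suppose that $a\leq1/t$ and $\alpha_f(\nu_\bx)\neq0$ at $J$. Change $\bx$ by $\SL_2(\Z)$ so that $\tau$ lies in the standard fundamental domain. Then $y\leq3$, and \eqref{gram} gives
\begin{equation}\label{short}
\|x_1\|_J^2\leq4/t,\qquad\|x_2\|_J^2\leq4/t.
\end{equation}

Let $P\subset G$ be the stabilizer of the plane spanned by $\bx_0$, and let $N$ be its unipotent radical. Let $\Gamma_P\subset\Gamma\cap P$ be the stabilizer of $\SL_2(\Z)\cdot\bx_0$. It is an extension of $\SL_2(\Z)\times\Sp_{2g-4}(\Z)$ by $\Gamma\cap N$.

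\begin{proposition}\label{basic}
The sum $\Theta_t(f,\eta)$ is locally finite and defines an exact form on $\A_g$. If $\eta$ has compact support, then so does $\Theta_t(f,\eta)$, and its class in $H_c^*(\A_g)$ is independent of $t$.
\end{proposition}
\begin{proof}
By \eqref{short} the sum is locally finite, and so is
\[\Psi_t=\sum_\bx\chi(ta)\,\alpha_f(\nu_\bx)\wedge\pr_\bx^*\eta.\]
Both sums are $\Gamma$-invariant and $d\Psi_t=\Theta_t(f,\eta)$.

For $\bx=\bx_0$, the map $(a,\tau,\pr_\bx):D\to\R_{>0}\times\mathfrak H\times D(W)$ is a principal $N$-bundle, by the Langlands decomposition of $P$. The group $\Gamma\cap N$ is cocompact in $N$. So if $\eta$ has compact support, the support of $\Phi_t(f,\eta,\bx_0)$ is compact modulo $\Gamma_P$. Hence $\Theta_t(f,\eta)$ has compact support. The same argument applies to $\Psi_t-\Psi_1$, because $\chi(ta)-\chi(a)$ has compact support in $\R_{>0}$.
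\end{proof}

The primitive $\Psi_t$ need not have compact support, so the class in $H^*_c(\A_g)$ can be nonzero. We write $\langle\Theta(f,\eta),\xi\rangle$ for its pairing with $\xi\in H^*(\A_g)$.

\begin{lemma}\label{taut}
Represent $\gamma\in R^*(\A_g)$ and $\bar\gamma$ by the same polynomial in the invariant Chern forms.
\begin{enumerate}
\item We have $\gamma-\pr_{\bx_0}^*\bar\gamma=d\zeta$ for a $P$-invariant form $\zeta$ on $D$.
\item If $\eta$ has compact support and $\xi\in H^*(\A_g)$, then
\[\langle\Theta(f,\eta),\gamma\xi\rangle=\langle\Theta(f,\eta\wedge\bar\gamma),\xi\rangle,\qquad\langle\Theta(f,\eta),\gamma\rangle=0.\]
\end{enumerate}
\end{lemma}
\begin{proof}
The smooth complex bundle with fiber $(V,J)$ is the $P$-equivariant sum of $I\oplus JI\cong I\otimes\C$ and the pullback of the corresponding bundle on $D(W)$. Give the first summand the trivial connection and the second the pullback of the invariant connection. The sum is a $P$-invariant connection whose Chern forms are pulled back from $D(W)$. The Chern--Weil transgression between it and the $G$-invariant connection gives (1).

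Unfolding the sum gives
\[\langle\Theta(f,\eta),\gamma\xi\rangle=\int_{\Gamma_P\backslash D}\Phi_1(f,\eta,\bx_0)\wedge\gamma\wedge\xi.\]
So the first identity in (2) follows from (1) and Stokes' theorem. Now take $\xi=1$. The pairing can be nonzero only if $\eta\wedge\bar\gamma$ has degree $g(g+1)-2g$. This exceeds $\dim_\R\A_{g-2}=(g-1)(g-2)$, so $\eta\wedge\bar\gamma=0$.
\end{proof}

\part{Proof of the main theorems}

\section{Periods over the cycles}\label{periods}

\begin{theorem}\label{periodthm}
Let $f\in S_{2g}$ and let $\eta$ be a closed form with compact support on $\A_{g-2}$. Then \eqref{periodA} and \eqref{periodB} hold. The signs are independent of $f$, $\eta$ and $d$.
\end{theorem}

We need the following statement, which is proved in Section \ref{estimates}.

\begin{proposition}\label{localization}
Fix $\cM$ and a compactly supported $\eta$. For all sufficiently large $t$ the following holds. If $\bx\in\mathcal X$, $M\in\cM$, and $\Phi_t(f,\eta,\bx)$ is nonzero at some point of $D(M_\R,M_\R^\bot)$, then
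\[I=(I\cap M_\R)\oplus(I\cap M_\R^\bot).\]
\end{proposition}

By Proposition \ref{basic} we may compute the periods with such a $t$. By Lemma \ref{restriction}(1), only those pairs $(M,\bx)$ contribute for which both $I\cap M_\R$ and $I\cap M_\R^\bot$ are lines. All the integrands below have compact support on the quotients in question, so unfolding is legitimate.

We also use the following fact. Let $x$ be a primitive vector in a unimodular symplectic lattice. Let $H(x)$ be the group of automorphisms of the lattice that fix $x$ and act trivially on $x^\bot/\R x$. It acts freely on the hyperplane $B=\{s\mid(x,s)=1\}$. It contains the translations by $\Z x$, and its quotient by them acts on $B/\R x$ as the lattice of integral translations. So, for the measure of Lemma \ref{restriction}(2),
\begin{equation}\label{heis}
H(x)\backslash B\text{ has volume one.}
\end{equation}

\subsection{Proof of Theorem \ref{periodthm} in case A}
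The group $\Gamma$ is transitive on $\cM$. Fix $M_1\in\cM$, write $\cL=M_1\oplus M_2$ as an orthogonal sum, and put $U_i=M_i\otimes\R$. Each contributing $\SL_2(\Z)$-orbit contains exactly two frames $\pm\bx$ with $x_i\in M_i$. These frames are the pairs of primitive vectors, and $\Sp(M_1)\times\Sp(M_2)$ permutes them transitively. Fix one of them, and let $\Gamma_i\subset\Sp(M_i)$ be the stabilizer of $x_i$. Then
\[\int_{\Gamma\backslash Z}\Theta_t(f,\eta)=\frac12\int_{(\Gamma_1\times\Gamma_2)\backslash D(U_1,U_2)}\Phi_t(f,\eta,\bx).\]
By Lemma \ref{restriction}(2), the integrand is
\[d\big(\chi(ta)\big)\wedge\alpha_f(X^{2r-1}Y^{2g-2r-1})\big|_{\tau=iy}\wedge\mu_1\wedge\mu_2\wedge\pr_\bx^*\eta.\]
The group $\Gamma_1\times\Gamma_2$ is an extension of $\Sp_{2r-2}(\Z)\times\Sp_{2g-2r-2}(\Z)$ by $H(x_1)\times H(x_2)$. The integral over $a$ is $1$. The integral of $\mu_1\wedge\mu_2$ over the fiber is $1$ by \eqref{heis}. By Lemma \ref{truncation}, the integral over $y$ is
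\[\int_0^{i\infty}f(\tau)\tau^{2g-2r-1}d\tau=(-1)^{g-r}\Lambda(f,2g-2r).\]
What remains is the integral of $\eta$ over $\A_{r-1}\times\A_{g-r-1}$. This proves \eqref{periodA}. \qed

\subsection{Proof of Theorem \ref{periodthm} in case B}
Let $I$ be the span of $\bx_0=(e_1,e_2)$. Unfolding gives
\[\int_{\Gamma\backslash Z}\Theta_t(f,\eta)=\int_{\Gamma_P\backslash Z}\Phi_t(f,\eta,\bx_0),\]
and only lattices $M$ for which $M\cap I$ has rank one contribute. At the cost of a factor $\frac12$, we sum over pairs $(M,m)$, where $m$ generates $M\cap I$.

Using $\Gamma_P$ we arrange that $m=ce_1$, for a unique $c>0$. Then $M=\Z m+\Z m'$ with $(m,m')=d$, and $m'$ is unique modulo $\Z m$. Put
\[h=(e_1,m'),\qquad b=(e_2,m'),\]
so that $ch=d$. An element of $\Gamma_P$ that fixes $e_1$ and sends $e_2$ to $e_2+je_1$ replaces $b$ by $b-jh$. So we may also arrange that $0\leq b<h$. The group that remains is the stabilizer of both $e_1$ and $e_2$. It is an extension of $\Sp_{2g-4}(\Z)$ by $\Gamma\cap N$.

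Fix $(c,h,b)$. For every $M$ with these invariants, the frame $\bx'=(e_1,\,e_2-\frac bhe_1)$ satisfies the hypothesis of Lemma \ref{restriction}(2) with $U_1=M_\R$. By \eqref{change}, on $D(M_\R,M_\R^\bot)$ we have
\begin{equation}\label{shifted}
\tau_{\bx_0}=\frac bh+iy,\qquad\nu_{\bx_0}(X,Y)=X\Big(Y-\frac bhX\Big)^{n-1}\mu_1\wedge\mu_2.
\end{equation}
Let $\mathcal F$ be the set of triples $(M,s_1,s_2)$, where $M$ has invariants $(c,h,b)$ and $s_i\in B_i$. It is the fiber over a given value of $(a,y,\pr_{\bx_0})$. We claim that
\begin{equation}\label{mass}
\int_{(\Gamma\cap N)\backslash\mathcal F}\mu_1\wedge\mu_2=c\,h^{n-1}.
\end{equation}

The space $M_\R^\bot$ maps isometrically onto $e_1^\bot/\R e_1$. This identifies $B_2$ with the hyperplane $(e_2,\cdot)=1$ in $e_1^\bot/\R e_1$, which does not depend on $M$. The group $\Gamma\cap N$ acts on this hyperplane through a surjection onto $H(e_2)$. By \eqref{heis} the quotient has volume one.

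Let $N_1$ be the kernel of this surjection. Its elements $n_v$ fix $e_1$, act trivially on $e_1^\bot/\R e_1$, and are parametrized by $v=n_ve_1'-e_1'\in\cL\cap I^\bot$. They satisfy
\[n_vm'\equiv m'+hv\pmod{\Z e_1}.\]
The planes $M_\R$ correspond to the classes of $m'$ modulo $\Z e_1$. These form a torsor under $(\cL\cap I^\bot)/\Z e_1\cong\Z^{n-1}$. So there are $h^{n-1}$ orbits of planes under $N_1$, and each plane has stabilizer $\{n_v\mid v\in\Z e_1\}$. This stabilizer translates the line $B_1=m'/h+\R e_1$ by $\Z e_1$, with quotient of length one. Each plane contains $c$ of the lattices $M$, because $M$ determines $m'$ modulo $\Z ce_1$. This proves \eqref{mass}.

By Lemma \ref{restriction}(3), all the terms carry the same sign. By \eqref{shifted}, \eqref{mass} and Lemma \ref{truncation}, the period is $\pm\frac12\int_{\A_{g-2}}\eta$ times
\[\sum_{ch=d}\ \sum_{0\leq b<h}c\,h^{n-1}\int_{b/h}^{i\infty}f(\tau)\Big(\tau-\frac bh\Big)^{n-1}d\tau.\]
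Substitute $\tau=(cz+b)/h$. Since $n+1=2g-1$, the sum becomes
\[\int_0^{i\infty}\sum_{ch=d}\ \sum_{0\leq b<h}\frac{c^{2g-1}}h\,f\Big(\frac{cz+b}h\Big)z^{n-1}dz=\int_0^{i\infty}(T_df)(z)\,z^{n-1}dz.\]
This equals $(-1)^{g-1}\Lambda(T_df,2g-2)$, which proves \eqref{periodB}. \qed

\subsection{Non-vanishing}
Let $f_1,\ldots,f_\ell$ be the normalized Hecke eigenforms in $S_{2g}$. We have $\Lambda(f_i,k)=(2\pi)^{-k}(k-1)!\,L(f_i,k)$, and the Euler product converges absolutely for $k>g+\frac12$. So
\begin{equation}\label{euler}
\Lambda(f_i,k)\neq0\quad\text{for integers }k\geq g+1.
\end{equation}
A cusp form whose first $\ell$ coefficients vanish is zero, so the matrix $(a_d(f_i))_{1\leq d,i\leq\ell}$ is invertible. As $2g-2\geq g+1$ and $T_df_i=a_d(f_i)f_i$, it follows that
\begin{equation}\label{invertible}
\big(\Lambda(T_df_i,2g-2)\big)_{1\leq d,i\leq\ell}\ \text{ is invertible.}
\end{equation}

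\begin{proposition}\label{independence}
Let $j\leq g-3$ and $\gamma_1,\ldots,\gamma_\ell\in R^j(\A_g)\otimes\C$. If $\sum_d\gamma_d[\NL_{g,d}]$ is tautological, then all $\gamma_d$ are zero.
\end{proposition}
\begin{proof}
Pair with $\Theta(f_i,\eta)$, where $\eta$ is closed with compact support. By Lemma \ref{taut}(2) and \eqref{periodB},
\[\sum_{d=1}^\ell\Lambda(T_df_i,2g-2)\int_{\A_{g-2}}\eta\wedge\bar\gamma_d=0\qquad(1\leq i\leq\ell).\]
By \eqref{invertible}, each integral vanishes. Since $\eta$ is arbitrary, Poincar\'e duality gives $\bar\gamma_d=0$ in $H^*(\A_{g-2})$. Now apply Lemma \ref{nonzero} and the injectivity of \eqref{bar} in degree $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
For $g\geq3$ the first assertion is Proposition \ref{independence} with $j=0$. For $g=2$ it is empty, since $\ell=0$. By Lemma \ref{nonzero}, $[\NL_{g,0}]$ is a nonzero tautological class. So the span has dimension at least $\ell+1=\dim M_{2g}$. By \eqref{modularity}, the assignment $a_d\mapsto[\NL_{g,d}]$ defines a linear map from $M_{2g}^\vee$ onto the span. This map is therefore bijective.
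\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
We may assume $2r\leq g$. The hypothesis on $g$ says that $\ell>0$. If $2r<g$, then $f=f_1$ satisfies $\Lambda(f,2g-2r)\neq0$ by \eqref{euler}. If $2r=g$, take $f=\Delta E_4^{(g-6)/2}$. It is positive on the imaginary axis, so $\Lambda(f,g)>0$.

By Lemma \ref{nonzero} and Poincar\'e duality, some closed compactly supported $\eta$ has nonzero integral over $\A_{r-1}\times\A_{g-r-1}$. By \eqref{periodA}, $\Theta(f,\eta)$ pairs nontrivially with $[\A_r\times\A_{g-r}]$. By Lemma \ref{taut}(2), this class is not tautological.
\end{proof}

\section{Estimates for the majorant}\label{estimates}

\subsection{Proof of Proposition \ref{localization}}
Since $\eta$ has compact support on $\A_{g-2}$, there is $\varepsilon>0$ with the following property. At every point of the support of $\eta$, all nonzero lattice vectors in $W$ have length at least $\varepsilon$. Take $t>\max\{4d,\,4d^2/\varepsilon^2\}$.

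Suppose that $\Phi_t(f,\eta,\bx)$ is nonzero at $J\in D(M_\R,M_\R^\bot)$. We may assume \eqref{short}. For $i=1,2$, put $v=d\cdot p_M(x_i)$. It lies in $\cL$ by \eqref{integrality}. Since $J$ preserves $M_\R$, the map $p_M$ is an orthogonal projection for the majorant. So $\|v\|_J\leq2d/\sqrt t$.

By \eqref{CS}, the integers $(x_1,v)$ and $(x_2,v)$ have absolute value at most $4d/t<1$. Hence $v\in I^\bot$. By \eqref{Iperp}, the image of $v$ in $W$ has length at most $\|v\|_J<\varepsilon$ at the point $\pr_\bx(J)$. Hence $v\in I$. So $p_M(I)\subset I$, which is the assertion. \qed

\subsection{Square integrability}
Give $D$ its $G$-invariant metric. Let $\cN(J)$ be the number of $v\in\cL$ with $\|v\|_J\leq2$.

\begin{proposition}\label{L2}
Let $g\geq4$. Then $\cN^2$ is square integrable on $\A_g$. Moreover, if $\xi_\bx$ are forms on $D$ of pointwise norm at most one, then
\[\sum_{\bx\in\SL_2(\Z)\backslash\mathcal X}\|\Phi_1(f,1,\bx)\wedge\xi_\bx\|\leq C\,\cN^2,\]
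where $C$ depends only on $f$.
\end{proposition}
\begin{proof}
By reduction theory \cite{Borel}, $\A_g$ is covered by a Siegel set. It has a bounded unipotent coordinate and torus coordinates $t_1,\ldots,t_g>0$. Put $t_{g+1}=1$. On the Siegel set the ratios $t_k/t_{k+1}$ are bounded below. The majorant of $\sum(u_ie_i+v_ie_i')$ is uniformly comparable to $\sum(t_i^{-2}u_i^2+t_i^2v_i^2)$. So $\cN=O(t_1\cdots t_g)$.

In the torus coordinates the invariant measure is $\prod_it_i^{-2(g+1-i)}dt_i/t_i$. In $\prod_it_i^{4-2(g+1-i)}$, the exponent of $t_k/t_{k+1}$ is
\[\sum_{i\leq k}\big(4-2(g+1-i)\big)=k(k+3-2g).\]
This is negative for $1\leq k\leq g$, because $g\geq4$. So $\cN^4$ is integrable.

The group $G$ is transitive on the pairs $(J,\bx)$ with given $(a,\tau)$. So the norm of $\Phi_1(f,1,\bx)$ is a continuous function of $(a,\tau)$. It is $\SL_2(\Z)$-invariant and has compact support modulo $\SL_2(\Z)$, hence it is bounded. By \eqref{short}, at most $\cN(J)^2$ terms are nonzero at $J$.
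\end{proof}

\section{Pure cohomology in low degree}\label{puresection}

In this section $g\geq5$, and coefficients are complex. Put
\[b(g)=\min\{4g-10,\ g(g+2)/4\}.\]
Note that $2g-2<b(g)$.

\subsection{Harmonic forms}
Let $\cH^*$ be the space of square integrable harmonic forms on $\A_g$. Let $\cT^*\subset\cH^*$ be the algebra of $G$-invariant forms. It is generated by the Chern forms, so its image in cohomology is $R^*(\A_g)$. Let $K\subset G$ be a maximal compact subgroup, and let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the complexified Cartan decomposition. We use the following known results.

\begin{enumerate}
\item[(a)] The image of $\cH^j\to H^j(\A_g)$ is $H^j_\pure(\A_g)$. This follows from Zucker's conjecture \cite{Looijenga,SS} and \cite[Lemma 2]{Durfee}.

\item[(b)] As a $\cT^*$-module, $\cH^*=\bigoplus_\Pi H^*(\mathfrak g,K;\Pi)^{\oplus m(\Pi)}$. Here $m(\Pi)$ is the multiplicity of $\Pi$ in the discrete spectrum of $L^2(\Gamma\backslash G)$. See \cite{BG,BC}.

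\item[(c)] By \cite{VZ}, each $\Pi$ that contributes is a module $A_{\mathfrak q}$, where $\mathfrak q=\mathfrak l\oplus\mathfrak u$ has Levi subgroup $L=\prod_j\mathrm U(p_j,q_j)\times\Sp_{2g-2k}(\R)$ and $k=\sum_j(p_j+q_j)$. Its cohomology is that of the compact dual of the symmetric space of $L$, shifted up in degree by
\[\kappa=\dim(\mathfrak u\cap\mathfrak p)=kg-\tfrac12k(k-1)-\sum_jp_jq_j.\]
The isomorphism is given by contraction with a generator of $\wedge^\kappa(\mathfrak u\cap\mathfrak p)$. So $\cT^*$ acts through restriction to $\mathfrak l\cap\mathfrak p$.

\item[(d)] By \cite{Arthur,AMR}, the cohomological part of the discrete spectrum is a sum over parameters $\psi=\boxplus_i\,\pi_i[d_i]$. See also \cite{CR} and Ta\"ibi's appendix to \cite{HT}. Each $\pi_i$ is a self-dual cuspidal representation of $\mathrm{PGL}_{n_i}$ of level one. The infinitesimal character of $\psi$ is $(g,g-1,\ldots,-g)$. The number $n_0d_0$ is odd. For $i\neq0$, $n_i$ is even and $4$ divides $n_id_i$. For a given $\psi$, each $\Pi$ occurs at most once. Its Levi subgroup has the factor $\Sp_{d_0-1}(\R)$, and $\lfloor n_i/2\rfloor$ unitary factors of rank $d_i$ for each $i$.
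\end{enumerate}

Let $\Pi_0$ be the module with $L=\mathrm U(1,1)\times\Sp_{2g-4}(\R)$, and let $\cE^*\subset\cH^*$ be its contribution. It lies in degrees from $2g-2$ to $g(g+1)-(2g-2)$. The next lemma continues the count in \cite[Theorem 33]{HT}.

\begin{lemma}\label{spectrum}
\begin{enumerate}
\item If $2p<b(g)$, then $\cH^{2p}=\cT^{2p}\oplus\cE^{2p}$.
\item We have $\dim\cE^{2g-2}\leq\ell$ and $\dim\cE^{2g}=2\dim\cE^{2g-2}$.
\item The $\cT^*$-module $\cE^*$ is generated by $\cE^{2g-2}$ and $\cE^{2g}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $\Pi$ occurs for the parameter $\psi$ and contributes in degree $2p<b(g)$. The compact duals have only even cohomology, so $\kappa$ is even and $\kappa<b(g)$. We have
\[\kappa\geq kg-\tfrac12k(k-1)-\tfrac14k^2.\]
The right side is concave in $k$. It equals $4g-10$ at $k=4$ and $g(g+2)/4$ at $k=g$. So $k\leq3$, and $d_0=2g-2k+1\geq5$.

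By (d), $k=\sum_i\lfloor n_i/2\rfloor d_i$. This forces $n_0=1$, and then $k$ is even. If $k=0$, then $\Pi$ is trivial. If $k=2$, then $\kappa=2g-1-\sum p_jq_j$. Since $\kappa$ is even, $\Pi=\Pi_0$. This proves (1).

In the last case $\psi=\pi_1[2]\boxplus1[2g-3]$, where $n_1=2$ and $\pi_1$ has infinitesimal character $\pm(g-\frac12)$. So $\pi_1$ is generated by one of $f_1,\ldots,f_\ell$. Thus $m(\Pi_0)\leq\ell$.

By (c), the cohomology of $\Pi_0$ is $H^*(\mathbb P^1\times\LG_{g-2})$, shifted by $2g-2$. This gives (2). The restriction $\cT^*\to H^*(\LG_{g-2})$ is surjective, since Chern forms restrict to Chern forms. The generator of $H^2(\mathbb P^1)$ has square zero. So it and $1$ generate $H^*(\mathbb P^1\times\LG_{g-2})$ over $\cT^*$, which gives (3).
\end{proof}

By (a) and Lemma \ref{spectrum}, the space $\cE^{2g-2}$ has dimension at most $\ell$ and maps onto $H_\pure^{2g-2}(\A_g)/R^{g-1}(\A_g)$. By Proposition \ref{independence} with $j=0$, it follows that
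\begin{equation}\label{lowest}
\cE^{2g-2}\xrightarrow{\ \sim\ }H_\pure^{2g-2}(\A_g)/R^{g-1}(\A_g)=\bigoplus_{d=1}^\ell\C\,[\NL_{g,d}].
\end{equation}

\subsection{The generators of degree $2g$}
Assume that $2g<b(g)$. The form $\Theta(f,1)$ is closed, and it is square integrable by Proposition \ref{L2}. The Kodaira decomposition and Lemma \ref{spectrum}(1) give
\begin{equation}\label{kodaira}
\Theta(f,1)=\gamma_f+u_f+z_f,\qquad\gamma_f\in\cT^{2g},\quad u_f\in\cE^{2g}.
\end{equation}
Here $z_f$ is an $L^2$ limit of differentials of compactly supported forms. So $z_f$ pairs to zero with every closed square integrable form. In particular it pairs to zero with $H^*_c(\A_g)$, and hence it is exact. Since $\Theta(f,1)$ is exact by Proposition \ref{basic}, we conclude that
\begin{equation}\label{dies}
[u_f]=-[\gamma_f]\in R^g(\A_g).
\end{equation}

\begin{lemma}\label{injective}
The linear map $S_{2g}\to\cE^{2g}$, $f\mapsto u_f$, is injective.
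\end{lemma}
\begin{proof}
Let $\gamma$ be the invariant form $\lambda_1^{(g-1)(g-2)/2}$, so that $\bar\gamma$ is a volume form on $\A_{g-2}$. Let $v\in\cE^{2g-2}$. The form $\gamma\wedge v$ is closed and square integrable. The form $\gamma_f\wedge\gamma\wedge v$ lies in $\cE^{g(g+1)}=0$. So \eqref{kodaira} gives
\begin{equation}\label{step1}
\int_{\A_g}u_f\wedge\gamma\wedge v=\int_{\A_g}\Theta(f,1)\wedge\gamma\wedge v.
\end{equation}

Take $\zeta$ as in Lemma \ref{taut}(1), and let $\zeta_\bx$ be its translate by an element of $\Gamma$ sending $\bx_0$ to $\bx$. Since $P$ is transitive on $D$, the forms $\zeta_\bx$ and $\pr_\bx^*\bar\gamma$ have constant norm. Put $\Xi=\sum_\bx\Phi_1(f,1,\bx)\wedge\zeta_\bx$. Then
\[d\Xi=\Theta(f,1)\wedge\gamma-\Theta(f,\bar\gamma).\]
By Proposition \ref{L2}, both $\Xi$ and $d\Xi$ are square integrable. So $\Xi\wedge v$ and its differential are integrable. Stokes' theorem for complete manifolds \cite{Gaffney}, applied on a finite cover, gives
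\begin{equation}\label{step2}
\int_{\A_g}\Theta(f,1)\wedge\gamma\wedge v=\int_{\A_g}\Theta(f,\bar\gamma)\wedge v.
\end{equation}

Let $0\leq\rho_j\leq1$ be compactly supported smooth functions on $\A_{g-2}$ tending to $1$ pointwise. The forms $\rho_j\bar\gamma$ are closed because they have top degree. The forms $\Theta(f,\rho_j\bar\gamma)$ tend to $\Theta(f,\bar\gamma)$ pointwise. By Proposition \ref{L2} they are bounded by a fixed multiple of $\cN^2$.

Given $1\leq d\leq\ell$, use \eqref{lowest} to choose $v$ with $[v]\equiv[\NL_{g,d}]$ modulo tautological classes. Dominated convergence, Lemma \ref{taut}(2) and \eqref{periodB} give
\begin{align*}
\int_{\A_g}\Theta(f,\bar\gamma)\wedge v&=\lim_j\,\langle\Theta(f,\rho_j\bar\gamma),[\NL_{g,d}]\rangle\\
&=\pm\tfrac12\,\Lambda(T_df,2g-2)\int_{\A_{g-2}}\bar\gamma.
\end{align*}
If $u_f=0$, then \eqref{step1} and \eqref{step2} show that $\Lambda(T_df,2g-2)=0$ for $1\leq d\leq\ell$. By \eqref{invertible}, $f=0$.
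\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
The map is defined over the rationals, so we may use complex coefficients. Since $p-g+1\leq g-3$, it is injective by Proposition \ref{independence}. By (a) and Lemma \ref{spectrum}(1), it remains to show that the class of every element of $\cE^{2p}$ lies in the image.

For $p<g-1$ we have $\cE^{2p}=0$. For $p=g-1$ we use \eqref{lowest}. Now let $p\geq g$, so that $2g<b(g)$. Consider the two subspaces
\[\lambda_1\wedge\cE^{2g-2},\qquad\{u_f\mid f\in S_{2g}\}\]
of $\cE^{2g}$. By \eqref{lowest} and Proposition \ref{independence} with $j=1$, the first has dimension $\ell$ and injects into $H^{2g}(\A_g)/R^g(\A_g)$. By Lemma \ref{injective} and \eqref{dies}, the second has dimension $\ell$ and maps to zero in this quotient. Since $\dim\cE^{2g}=2\ell$, their sum is all of $\cE^{2g}$.

By Lemma \ref{spectrum}(3), the $\cT^*$-module $\cE^*$ is therefore generated by $\cE^{2g-2}$ and the forms $u_f$. By \eqref{lowest} and \eqref{dies}, the classes of these generators lie in the $R^*(\A_g)$-module generated by $1,[\NL_{g,1}],\ldots,[\NL_{g,\ell}]$. Hence so does the class of every element of $\cE^{2p}$. \qed

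\end{document}
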